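\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true, linkcolor=blue]{hyperref}

\let\phi\varphi
\newcommand{\R}{\mathbb R}
\newcommand{\bD}{\mathbb D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\Ph}{\Phi}
\newcommand{\Ad}{\operatorname{Ad}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{Almost every minimizer in a Carnot group is a normal extremal}
\author{Claude}
\date{Autonomous unpublished manuscript}

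\begin{abstract}
We prove the minimizing Sard conjecture for all Carnot groups, of any rank
and any step: the endpoints of the abnormal length minimizers issuing from a
point form a set of measure zero. So the distance from a point is real
analytic on an open set of full measure, and on this set the Riemannian
penalty method converges together with its renormalized vertical velocities.

The proof rescales the group along the extremals themselves. We select an
extremal tangent model, near which the distance satisfies a one-sided
subelliptic inequality, and a square function estimate carries this
information down to arbitrarily small scales.
\end{abstract}

\maketitle

\section{Introduction}

When a control system is linear in the controls and the cost is quadratic,
the optimal trajectories are the shortest horizontal curves of a
sub-Riemannian geometry. The maximum principle offers two kinds of
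candidates. The normal extremals solve a system of ordinary differential
equations. The abnormal ones are the critical points of the endpoint map, and
there is no comparable way to compute them. It is therefore a basic question
how much of the optimal control problem the normal extremals solve.

We shall work in Carnot groups, the infinitesimal models of sub-Riemannian
geometry. Thus $G$ is a simply connected Lie group with Lie algebra
$\fg=\fg_1\oplus\dots\oplus\fg_s$, where $[\fg_1,\fg_j]=\fg_{j+1}$, and
$\fg_1$ carries a scalar product. Minimizers are parametrized on $[0,1]$ with
constant speed, and measure means Haar measure. For background see
\cite{ABB,Mont}.

Gover and Slov\'ak \cite{GS} obtain non-holonomic equations for the normal
extremals by multiplying the metric on a complement of the distribution by
$1/\de$, renormalizing the complementary part of the velocity, and letting
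$\de\to0$. A minimizer is found in this way only if the renormalized
velocities stay bounded. This can fail, since Carnot groups contain
minimizers that are not normal \cite{GK}. Minimizers of analytic structures
may even branch and lose smoothness \cite{RSS}.

The \emph{minimizing Sard conjecture} asserts that the abnormal minimizers
from a given point reach only a set of measure zero, see \cite{Aopen,Rif}.
This set is closed, and by the work of Rifford and Tr\'elat \cite{RT} and of
Agrachev \cite{Asm} it has empty interior. For Carnot groups the conjecture
was proved in step two in \cite{AGL} and in step three in \cite{LMOPV}.
Further cases, under restrictions on the rank, the step or the brackets, are
treated e.g.\ in \cite{BV,LLNPR,Rif}. The stronger Sard conjecture, which
concerns all abnormal curves, has recently been disproved for smooth
distributions \cite{LRT,WZ}.

Here we prove the minimizing conjecture in every Carnot group. We make no
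attempt to describe the abnormal curves. As in \cite{Asm,RT,Rif}, we touch
the distance from below by smooth functions. The new point is to do so after
rescaling, with weights dictated by the endpoint map along a normal extremal.
Among all limits of such rescalings we maximize first the growth of the
resulting flag, and then a trace of the second derivative. This yields a
linear subelliptic inequality. Its coefficients come from a frame that turns
with the extremal at every scale, and the main analytic task is to control
the accumulated effect of this turning.

Several tools are borrowed. The rescalings are modelled on \cite{NSW}, and
their compactness uses the Bautin ideal as in \cite{RY}. Approximation by
quadratic polynomials and linearization near a smooth solution follow
Caffarelli \cite{Caf} and Savin \cite{Sav}. The last section adapts the
coefficients of Dorronsoro \cite{Dor} and the stopping time method of
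Calder\'on and Zygmund.

Our results are the following. Theorem \ref{main} says that almost every
point is joined to a given closed set by a unique shortest curve, and that
this curve is normal. Theorem \ref{sard} deduces the minimizing Sard
conjecture, and shows that the limit procedure of \cite{GS} finds the
minimizer for almost every endpoint. The tangent model is described in
Theorem \ref{model}. Section 4 reduces Theorem \ref{main} to the packing
estimate of Theorem \ref{packing}, which is proved in section 5. We do not
treat general smooth or analytic manifolds, nor abnormal curves that fail to
minimize.

\section{Normal extremals and changes of scale}

\begin{thm}\label{main}
Let $G$ be a Carnot group and $T\subset G$ a non-empty closed set. For almost
every $y\in G\setminus T$ there is exactly one shortest horizontal curve from
$T$ to $y$, and it is a normal extremal.
\end{thm}

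Fix a scalar product on a complement of $\fg_1$. Write $g^{1/\de}$ for the
left-invariant Riemannian metric in which the two summands are orthogonal and
this product is multiplied by $1/\de$.

\begin{thm}\label{sard}
In every Carnot group the endpoints of the abnormal minimizers from the
identity form a set of measure zero. The distance from the identity is real
analytic on an open set $U$ of full measure. For $y\in U$ and small $\de>0$,
the $g^{1/\de}$-minimizer to $y$ is unique, and its covector extends
analytically to $\de=0$, where it is the covector of the sub-Riemannian
minimizer.
\end{thm}

\begin{proof}
Let $U$ be the set of points, other than the identity, whose minimizer is
unique and normal, with a covector that is a regular point of the exponential
map. This map factors through the endpoint map, so such a minimizer is not
abnormal. By \cite{Asm}, see also \cite[Chapter 11]{ABB}, the set $U$ is open
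and on it the covector is given by a local inverse of the exponential map.
Hence the distance is analytic on $U$. Theorem \ref{main} and Sard's theorem
for the exponential map show that $U$ has full measure.

Let $y\in U$ have the optimal control $u$. Write the velocity of a
$g^{1/\de}$-minimizer as $(u_\de,\sqrt\de\,v_\de)$, so that
$\|u_\de\|^2+\|v_\de\|^2\le\|u\|^2$. Weak continuity of the endpoint map and
uniqueness give $(u_\de,v_\de)\to(u,0)$ weakly in $L^2$, hence strongly. The
endpoint map is a submersion at $u$, so the Lagrange multipliers converge
too. The Hamiltonian is affine in $\de$, and the analytic implicit function
theorem finishes the proof.
\end{proof}

The rest of the paper is the proof of Theorem \ref{main}. Points with two
shortest curves form an $F_\sigma$ set, and so do points with a normal one.
Thus it suffices to fix a compact set $A\subset G\setminus T$ of positive
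measure and to find \emph{one} point of $A$ with the asserted property. We
assume $d=\dim G\ge3$, since otherwise $G$ is Euclidean. We put
$m=\dim\fg_1$ and $\bD=\{t\in\mathbb C:|t-1|\le1\}$.

We shall record the cost in an additional central coordinate.

\begin{definition}
A \emph{system} $\Si=(\fh,Z)$ consists of a nilpotent Lie algebra structure
$\fh$ on $\R^{d+1}=\langle e_0,\dots,e_d\rangle$ with $e_0$ central, and of
linear maps $Z(t):\R^m\to\fh$, $t\in[0,1]$, which extend holomorphically to a
neighbourhood of $\bD$ and whose values generate $\R^d=\fh/\R e_0$. A
\emph{potential} is a function $F$ on $\fh$, possibly with infinite values,
such that $F(\hat y+ce_0)=F(\hat y)-c$.
\end{definition}

We identify $\fh$ with its group, vectors with left-invariant vector fields,
and differentials of functions with elements of $\fh^*$. A point
$\hat y\in\fh$ projects to $y\in\R^d$. The difference of two potentials is a
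function on $\R^d$. Systems are compared by means of their structure
constants and the supremum norm on $\bD$.

For a control $u\in L^2([0,1],\R^m)$ let $c_u$ solve
$\dot c=c\cdot(Zu+\frac12|u|^2e_0)$ with $c(1)$ the identity, and put
$$
E_Z(u)=c_u(0)^{-1},\qquad Z^u(t)=\Ad_{c_u(t)}\bigl(Z(t)+e_0u(t)^{\top}\bigr).
$$
Thus $E_Z$ is the endpoint map. If $c'_v$ is the path of $v$ for $Z^u$, then
differentiation shows that $c_{u+v}=c'_vc_u$. Hence
\begin{equation}\label{variation}
E_Z(u+v)=E_Z(u)E_{Z^u}(v),\qquad (Z^u)^v=Z^{u+v}.
\end{equation}
A control $u$ is \emph{normal}, with covector $p\in\fh^*$, if $p(e_0)=-1$ and
$p\circ Z^u=0$. In terms of $p(t)=p\circ\Ad_{c_u(t)}$ this reads
\begin{equation}\label{normal}
u^\top=p(t)\circ Z(t),\qquad \dot p(t)=p(t)\circ\operatorname{ad}_{Zu},
\qquad p(1)=p.
\end{equation}
So $p$ determines $u$, and we write $u=u_p$. We call $p$ \emph{admissible} if
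the solution is holomorphic near $\bD$. This condition is open in $(\Si,p)$.

Given $\hat y$, a control $u$ holomorphic near $\bD$, a number $r>0$, and a
linear isomorphism $\al:\R^{d+1}\to\fh$ with $\al e_0=r^2e_0$, we form the
\emph{rescaling}
\begin{equation}\label{rescale}
\fh'=\al^*\fh,\qquad Z'=r\al^{-1}Z^u,\qquad
F'(\hat x)=r^{-2}F(\hat y\cdot\al\hat x).
\end{equation}
Subsets of $\R^d$ are pulled back in the same way. By \eqref{variation} we
have $Z'^v=r\al^{-1}Z^{u+rv}$, and a rescaling of a rescaling is a rescaling.

Our original data are the set $A$, the systems
$\Si^\tau=(\R e_0\oplus\fg,\sqrt\tau X)$, where $0<\tau\le1$ and
$X:\R^m\to\fg_1$ is an isometry, and the potential
$$
F(y+ce_0)=\tfrac12\operatorname{dist}(T,y)^2-c .
$$
The system $\Si^\tau$ describes the time interval $[1-\tau,1]$, and for it
\eqref{normal} are the usual equations of the normal extremals. By varying
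the last part of a shortest curve we see that for every $\hat y$ there is a
control $u$ with
\begin{equation}\label{optimal}
F(\hat y\cdot E_{Z^u}(v))\le F(\hat y)\qquad\text{for all }v.
\end{equation}
This property passes to all rescalings.

Call $y$ \emph{good} if there are a normal control $a$ and a constant $C$
such that
\begin{equation}\label{good}
F(\hat y\cdot k)\ge F(\hat y)-C\la^2
\end{equation}
whenever $k$ is the endpoint of a curve from the identity, of sufficiently
small length $\la$, with velocity in the span $V$ of the values of $Z^a$.
This notion is invariant under rescaling.

\begin{lemma}\label{junction}
If $y$ is good for some $\Si^\tau$, then the shortest curve from $T$ to $y$
is unique and normal.
\end{lemma}

\begin{proof}
Continue $a$ from $[1-\tau,1]$ to a normal control of $\Si^1$ on $[0,1]$. By
analyticity this does not enlarge $V$. Let $u$ be the control of a shortest
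curve from $z\in T$ to $y$, and $\hat y=zE_X(u)$, so that $F(\hat y)=0$. Let
$t_0$ be minimal with $u=a$ almost everywhere on $[t_0,1]$, and suppose
$t_0>0$. For small $\sigma>0$ put $v=(u-a)1_{[t_0-\sigma,t_0]}\ne0$. Since
$u-v=a$ on $[t_0-\sigma,1]$, formula \eqref{variation} gives
$$
zE_X(u-v)=\hat y\cdot k-\tfrac12\|v\|^2e_0,
$$
where $k$ is reached by a curve with velocity in $V$ and length
$O(\sqrt\sigma\|v\|)$. The potential is non-positive at the left hand side.
So \eqref{good} gives $\frac12\|v\|^2\le C'\sigma\|v\|^2$, which is absurd
for small $\sigma$. Thus $u=a$.
\end{proof}

We shall find a good point by passing to limits. Call a sequence of vector
valued functions \emph{tame} if it has the form $h(t,\la_i)$, where
$\la_i\to\la_\infty$ in a finite dimensional space and $h$ is holomorphic
near $\bD\times\{\la_\infty\}$. Suppose the structure constants converge and
$Z_i$ is tame. Then $Z_i^{u_i}$ is tame for tame $u_i$, and $u_{p_i}$ is tame
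if $p_i$ converges to a covector admissible for the limit system. Both facts
follow from holomorphic dependence on parameters.

\begin{lemma}\label{bautin}
If $h_i$ is tame, $\Theta_i$ are linear maps into a fixed finite dimensional
space, and $\Theta_ih_i$ is bounded on $[0,1]$, then $\Theta_ih_i$ has a tame
subsequence.
\end{lemma}

\begin{proof}
We treat each component separately and include the normalized row of
$\Theta_i$ among the parameters. So we may assume that
$h=\sum a_j(\la)(t-1)^j$ is scalar and that the $\Theta_i$ are numbers. The
germs $a_j$ generate an ideal with finitely many generators $a_0,\dots,a_J$.
By Cartan's division theorem with bounds \cite[II.D]{GR}, on a small polydisc
each $a_j$ is a combination of these, with coefficients bounded by
$C\sup|a_j|$. Hence $h=\sum_{j\le J}a_j(\la)h^j(t,\la)$, where $h^j$ is
holomorphic near $\bD\times\{\la_\infty\}$ and
$h^j=(t-1)^j+O((t-1)^{J+1})$. The $h^j(\cdot,\la_\infty)$ are linearly
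independent. So the numbers $\Theta_ia_j(\la_i)$ are bounded, and we take
them as further parameters.
\end{proof}

For potentials we use $\Gamma$-convergence \cite{DM}. Thus $F_i\to F$ means
that $\liminf F_i(x_i)\ge F(x)$ whenever $x_i\to x$, and that
$F_i(x_i)\to F(x)$ for some such sequence. On lower semicontinuous functions
this convergence is compact and metrizable. A strict local minimum point of
the limit is a limit of local minimum points.

\begin{definition}
A \emph{limit} $(\Si,F,O)$ consists of a system, a potential and an open set
$O\subset\R^d$, for which there are rescalings $(\Si_i,F_i,A_i)$ of the
original data such that $\Si_i\to\Si$ with $Z_i$ tame, $F_i\to F$, and
$1_{A_i}\to1$ in $L^1_{\rm loc}(O)$. A \emph{contact} of this limit is a pair
$(x,\phi)$, where $\phi$ is a smooth potential, $F-\phi$ has a finite local
minimum at $x\in O$, and $d\phi(x)$ is admissible.
\end{definition}

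Contacts exist. Indeed, take a density point of $A$ for the metric balls and
lift it to $\{F=0\}$. Rescale $\Si^{c\tau}$ there with $u=0$, $r^2=\tau$, and
$\al|_\fg$ the dilation by $\tau$. Then $Z'=\sqrt cX$. The potentials are
locally equi-Lipschitz for the Carnot distance, so along a sequence
$\tau\to0$ they have a continuous limit. This can be touched from below
somewhere, and the covector is admissible if $c$ is small.

For a control $\omega$ consider the left-invariant operator
$$
H^Z_\omega=2\iint_{t'<t}\bigl(Z(t')\omega(t')\bigr)
\bigl(Z(t)\omega(t)\bigr)\,dt'\,dt .
$$
It is the square of the vector field $\int Z\omega$, plus an integral of
brackets. At every contact, with $u=u_{d\phi(x)}$, we have
\begin{equation}\label{second}
H^{Z^u}_\omega\phi(x)\le\|\omega\|^2 .
\end{equation}
For a rescaling of the original data this follows from \eqref{optimal}, since
$v\mapsto\phi(\hat x\cdot E_{Z^u}(v))$ has a local maximum at zero. Its first
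derivative identifies $u$, and its second derivative gives \eqref{second}.
The inequality passes to limits after making the minimum strict by a term of
order four.

\section{An extremal tangent model}

For a contact with control $u$, let $V^j\subset\R^d$ be spanned by the
brackets of length at most $j$ of the values of $Z^u$. Among all contacts of
all limits, \emph{choose one for which $\sum_{j=1}^d\dim V^j$ is maximal}.

Choose a basis $Y_1(u),\dots,Y_d(u)$ modulo $e_0$, adapted to this flag, with
weights $w_a$, as follows. If $w_a=1$, then $Y_a(u)=\int Z^u\eta_a$ for a
fixed control $\eta_a$. Otherwise $Y_a(u)$ is a fixed iterated bracket of
$w_a$ of the former vectors. The same formulae define $Y_a(u)\in\fh$ for
every system and every control. We give $e_0$ the weight $w_0=2$ and set
$$
\al_{u,r}e_a=r^{w_a}Y_a(u),\qquad \al_{u,r}e_0=r^2e_0 .
$$

\begin{example}
Weights of this kind differ from those of $G$. In the Engel algebra, with
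$[X_1,X_2]=X_3$ and $[X_2,X_3]=X_4$, the line in the direction $X_1$ has
$Z^u=(X_1+e_0,\ X_2+(t-1)X_3)$. Its flag gives the weights $1,1,1,2$.
\end{example}

Normalize the chosen contact $(x,\phi)$ by $F(\hat x)=\phi(\hat x)=0$,
rescale by $\al_{u,r}$, and let $r\to0$. The values of $Z^u$ lie in the span
of the $Y_a(u)$ of weight one, because this holds modulo $e_0$ and $d\phi(x)$
annihilates all these vectors. So the systems converge to a \emph{graded}
system $\Si_0=(\fh_0,Z_0)$, in which the values of $Z_0$ span the first layer
and $Y_a(0)=e_a$. The rescaled $\phi$ converge to a homogeneous polynomial
$\psi$ of weight two.

A diagonal argument and Lemma \ref{bautin} now provide a sequence
$(\Si_i,F_i,A_i)$ of rescalings of the original data with a limit
$(\Si_0,F_\infty,\R^d)$, where $F_\infty\ge\psi$ and $F_\infty(0)=0$. We fix
this sequence.

Let $\cP$ be the space of polynomials on $\R^d$ of weighted degree at most
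two, and $\hat\cP=\cP-x_0$ the corresponding potentials. We write $P^{(2)}$
for the part of weight two, and call $P$ homogeneous if $P=P^{(2)}$.

\begin{definition}
A \emph{ball} in a system is a triple $B=(y,P,r)$, where $P$ is a smooth
potential, $dP(y)$ is admissible, and $\al_{u,r}$ is invertible for
$u=u_{dP(y)}$. It determines the rescaling by $\al_{u,r}$ at the lift
$\hat y$ with $P(\hat y)=0$. We write $\Si_B$ for the rescaled system and
$\Ph_B(x)=y\cdot\al_{u,r}x$ for the chart on $\R^d$. Functions and potentials
$h$ are rescaled as in \eqref{rescale}, and the result is denoted $h_B$.
\end{definition}

The chart has constant Jacobian. By \eqref{variation} we have the
\emph{composition rule}: the ball $(x,P'_B,\tau)$ in $\Si_B$ gives the same
rescaling as the ball $(\Ph_B(x),P',\tau r)$.

A sequence of balls $(y,P,r)$ in the systems $\Si_i$ will be called
\emph{small} if $i\to\infty$, $y\to0$, $r\to0$, and $P\in\hat\cP$ converges
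to a homogeneous $\phi$. Then the controls are tame and tend to zero, so
$Y_a(u)\to e_a$. Scaling by $r$ multiplies a monomial of weight $w$ by
$r^{w-2}$, and the $e_c$-component of $[e_a,e_b]$ by $r^{w_a+w_b-w_c}$. This
has the following consequences.

\begin{enumerate}
\item[(S1)] We have $P_B\to\phi$, since $P_B$ has no terms of weight less
than two. A bounded element of $\cP$ or $\hat\cP$ rescales to an element of
the same space plus $O(r)$.
\item[(S2)] For $q\in\cP$ there is a unique $\tilde q\in\cP$ such that
$\tilde q^{(2)}=q^{(2)}$ and $\tilde q_B-q$ has no terms of weight less than
two. We have $\tilde q\to q^{(2)}$ and $\tilde q_B\to q$.
\item[(S3)] The structure constants of $\Si_B$ with $w_c<w_a+w_b$ are $O(r)$.
If the $\Si_B$ are bounded, then a subsequence is tame by Lemma \ref{bautin}.
Its limit is \emph{triangular}, that is, its brackets and its $Z$ differ from
those of $\Si_0$ only by terms of higher weight.
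\end{enumerate}

Let $\cM$ be the set of homogeneous $\phi\in\hat\cP$ for which some small
sequence with $P\to\phi$ has a limit $(\Si_0,F,\R^d)$ with $F\ge\phi$ and
$F(0)=0$. It is closed, by a diagonal argument. It contains $\psi$, as we see
from the balls $(0,\psi,r)$ with $r\to0$ slowly. Fix an orthonormal basis
$\omega_j$ of $L^2$ and put
$$
L^Z=\sum_{j\ge1}2^{-j}H^Z_{\omega_j},\qquad
L^{Z_0}=\sum_{w_a=w_b=1}\Lambda^{ab}e_ae_b .
$$
The symmetric part of $\Lambda$ is positive definite. For $\phi$ of weight
two we denote the constant $L^{Z_0}\phi$ by $\ell(\phi)$.

\begin{lemma}
The function $\ell$ attains its maximum on $\cM$.
\end{lemma}

\begin{proof}
By \eqref{second}, the quadratic form $\|\omega\|^2-H^{Z_0}_\omega\phi$ is
non-negative for $\phi\in\cM$. A lower bound on $\ell(\phi)$ bounds each of
its diagonal entries in the basis $\omega_j$, and hence each entry. The form
determines $Z_0(t')Z_0(t)\phi$ for $t'<t$. By analyticity it determines all
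$e_ae_b\phi$ with $w_a=w_b=1$, and so it determines $\phi$. As $\hat\cP$ is
finite dimensional, the superlevel sets of $\ell$ in $\cM$ are compact.
\end{proof}

We \emph{fix a maximizer $\phi_0$}. The next lemma is the purpose of our two
extremal choices.

\begin{lemma}\label{extremal}
Let $(x,\phi)$ be a contact, with control $v$, of a limit $(\Si,F,O)$ of a
small sequence. Then the ball $(x,\phi,\tau)$ has the system $\Si_0$ for every
$\tau>0$, and $L^{Z^v}\phi(x)\le\ell(\phi_0)$.
\end{lemma}

\begin{proof}
Since $\Si$ is triangular, $Z^v-Z_0$ has weights at least two, and
$Y_a(v)-e_a$ has weights greater than $w_a$. So each $V^j$ of this contact
has at least the dimension that it has for the chosen one. By maximality the
dimensions agree.

Hence $Z^v$ takes values in the span of the $Y_a(v)$ of weight one, the
$e_0$-component being excluded as before. Also $[Y_a,Y_b]$ is a combination
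of $e_0$ and of the $Y_c$ with $w_c\le w_a+w_b$. By triangularity the
coefficients of weight less than $w_a+w_b$ vanish, and the others are those
of $\Si_0$. This proves the first claim.

Normalize $F(\hat x)=\phi(\hat x)=0$. As $\tau\to0$ the rescaled $\phi$
converge to a homogeneous $\psi'$ with $\ell(\psi')=L^{Z^v}\phi(x)$. A
subsequence of the rescaled $F$ converges to a potential which is at least
$\psi'$ and vanishes at zero. We have to show that $\psi'\in\cM$.

The potential $\phi'(\hat z)=\psi'(\al_{v,1}^{-1}(\hat x^{-1}\hat z))$ lies
in $\hat\cP$ and has $\phi'^{(2)}=\psi'$, again by triangularity. Its
differential at $x$ annihilates $Z^v$, so it defines the same rescalings at
$x$ as $\phi$. By (S1) and (S2) there are $P'\to\psi'$ with $P'_B\to\phi'$
along our small sequence. The balls $(\Ph_B(x),P',\tau r)$, with $\tau\to0$
slowly, form the required small sequence.
\end{proof}

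In $\Si_0$ the covector $d\phi_0(x)$ vanishes in weights above two, is
constant in weight two, and in weight one depends linearly on the first layer
$x^{(1)}$ of $x$. So \eqref{normal} is a linear equation for it. Thus it is
admissible, and its control $u(x)$ is linear in $x^{(1)}$. For functions on
$\R^d$ we define
$$
Lh(x)=\bigl(L^{Z_0^{u(x)}}h\bigr)(x).
$$
A \emph{supersolution} is a lower semicontinuous function $g>-\infty$ such
that $Lh(x)\le0$ whenever $h$ is smooth and $g-h$ has a finite local minimum
at $x$.

\begin{cor}\label{linear}
For a sequence $\ka\to0$ let $(\Si_\ka,F_\ka,O)$ be limits of small sequences,
with $\Si_\ka\to\Si_0$. Let $\phi_\ka\to\phi_0$ be homogeneous, with
$\ell(\phi_\ka)=\ell(\phi_0)$. If $(F_\ka-\phi_\ka)/\ka\ge-1$ on $O$, then
every $\Gamma$-limit of these functions is a supersolution on $O$.
\end{cor}

\begin{proof}
A strict local minimum with test function $h$ is approximated by contacts
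$(x_\ka,\phi_\ka+\ka h)$, whose controls $v$ tend to $u(x)$. By triangularity
$L^{Z^v}\phi_\ka=\ell(\phi_\ka)$. So Lemma \ref{extremal} gives
$L^{Z^v}h(x_\ka)\le0$, and we pass to the limit.
\end{proof}

\begin{thm}\label{model}
The potential $F$ in the definition of $\phi_0\in\cM$ equals $\phi_0$. Every
ball $(x,\phi_0,\tau)$ in $\Si_0$ rescales the pair $(\Si_0,\phi_0)$ to
itself. If $\Ph_{x,\tau}$ is its chart, then $x*x'=\Ph_{x,1}(x')$ makes
$\R^d$ a Carnot group with dilations $\Ph_{0,\tau}$. On this group $L$ is a
sub-Laplacian plus a left-invariant vector field of weight two.
\end{thm}

\begin{proof}
We work modulo $e_0$ and first show that the vector fields
$x\mapsto Z_0^{u(x)}(t)b$, $b\in\R^m$, are bracket generating. They are
homogeneous of degree $-1$, so they generate a finite dimensional Lie
algebra. Let $\mathcal X$ consist of the combinations of its elements with
coefficients smooth in $(t,x)$. For $t$ near $1$ consider the local
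diffeomorphisms $\Psi_t(x)=x\cdot c_{u(x)}(t)$. Differentiation shows that
$\xi=\Psi_t^*(Z_0(t)b)$ is the solution of
$$
\xi=Z_0^{u(x)}(t)b+\int_t^1Z_0^{u(x)}(t')\,u(\xi^{(1)})(t')\,dt' .
$$
The first layer of this equation determines $\xi^{(1)}$, and it follows that
$\xi\in\mathcal X$. Hence the generator $W=\Psi_t^*(Z_0(t))\,u(x)(t)$ of
$\Psi_t$ is in $\mathcal X$. The formula
$\partial_t\Psi_t^*N=\Psi_t^*\dot N+[W,\Psi_t^*N]$ now shows inductively that
the pullbacks of all $t$-derivatives of $Z_0b$ are in $\mathcal X$. At $t=1$
the map $\Psi_t$ is the identity, and these derivatives span the first layer
by analyticity. This proves the claim.

Apply Corollary \ref{linear} to $(F-\phi_0)/\ka$. The limit is zero on the
closed set $\{F=\phi_0\}$, which contains the origin, and is $+\infty$
elsewhere. Where a Euclidean ball with centre $z$ touches this set from
outside, test with $e^{-j|x-z|^2}$ for large $j$. This shows that the above
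vector fields are tangent to the ball. By Bony's theorem
\cite[Th\'eor\`eme 2.1]{Bony}, a closed set with this property is invariant
under their flows. So it is all of $\R^d$.

Now every $(x,\phi_0)$ is a contact, and Lemma \ref{extremal} shows that the
rescaled system is $\Si_0$. The rescaled $\phi_0$ has the same part of weight
two and no other terms. The composition rule becomes
$$
\Ph_{x,\tau}\circ\Ph_{x',\tau'}=\Ph_{\Ph_{x,\tau}(x'),\tau\tau'} .
$$
Thus $*$ is a polynomial group law, the $\Ph_{0,\tau}$ are automorphisms, and
the vector fields $Y_a(u(x))$ are left-invariant. Those of weight one
generate, as we have just seen. Finally,
\begin{equation}\label{L}
Lh(x)=\sum\Lambda^{ab}\bigl(Y_a(u(x))Y_b(u(x))h\bigr)(x)
\end{equation}
and $L(h\circ\Ph_{x,\tau})=\tau^2(Lh)\circ\Ph_{x,\tau}$, which gives the last
assertion.
\end{proof}

In \eqref{L}, and in similar expressions below, the vectors are
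\emph{frozen} at $x$ before they are applied as left-invariant fields of the
system.

Let $D_R$ be the open Carnot ball of radius $R$ about zero in $(\R^d,*)$, and
let $\mathsf Q\ge3$ be the homogeneous dimension. Write $\cK$ for the set of
supersolutions $g\ge-1$ on $D_{20}$ with $\min_{\overline D_1}g\le1$. It is
compact for $\Gamma$-convergence. We need some standard potential theory.

\begin{lemma}\label{potential}
Each $g\in\cK$ is locally integrable, and $-Lg$ is a non-negative measure. If
$g\ge h$ almost everywhere on an open set, with $h$ continuous, then $g\ge h$
on that set. On $\cK$, $\Gamma$-convergence implies convergence in
$L^1_{\rm loc}$.
\end{lemma}

\begin{proof}
By \cite[Theorem 2.1]{Fol}, both $-L$ and its transpose $-L^t$ have
fundamental solutions that are homogeneous of degree $2-\mathsf Q$ and smooth
off the origin. They are positive by the maximum principle. Let $N$ be the
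one for $-L^t$. Take a smooth convex $\Theta$ which vanishes near zero, has
slope one near infinity, and is strictly convex on a long interval. Then
$L^t\Theta(N)=k-\de_0$, where $k$ is a smooth compactly supported probability
density, positive on a dense open part of $D_2\setminus D_1$. Hence
\begin{equation}\label{mean}
g(x)\ge\int g(\Ph_{x,\tau}(z))k(z)\,dz
\end{equation}
for smooth supersolutions and small $\tau$. A general one is locally an
increasing limit of semiconcave ones, by truncation and infimal convolution
with left translations. These satisfy $Lg\le0$ as distributions, and so
\eqref{mean} holds in general.

The second convolution power of $k$ is positive near zero. So \eqref{mean}
and a chain of balls bound $\cK$ in $L^1_{\rm loc}$, and the first two claims
follow. Let $g_j\to g$ in $\cK$, and let the measure $\sigma$ be a weak limit
of the $g_j$. Fatou's lemma gives $g\le\sigma$. Passing to the limit in
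\eqref{mean} and letting $\tau\to0$ gives $g\ge\sigma$. Since also
$(g-g_j)_+\to0$ in $L^1_{\rm loc}$, the last claim follows.
\end{proof}

\section{Nested families of flat balls}

Take the small sequence $B_0=(y_0,P_0,r_0)$ that exhibits $\phi_0\in\cM$, and
keep the index $i$ for it. By (S2) we may arrange $P_0^{(2)}=\phi_0$. Let
$\ep_i\to0$ slowly, so that in particular
$|D_{20}\setminus\Ph_{B_0}^{-1}A_i|\le\ep_i^3$. We write $B(R)=\Ph_B(D_R)$
and $|B|=|B(1)|$, and we normalize the measure in $\Si_i$ by $|B_0|=1$.

Constants denoted $C_0$ depend only on the model. We choose $\rho>0$ with
$C_0\rho\le\frac14$ for the finitely many such constants below. Next we
choose, in this order, a small $\mu_0$, a small $\theta$, a large $K$, a
small $\ka$ and a large $i$. The symbol $o(1)$ means a quantity that tends to
zero, uniformly over the balls considered, when first $i\to\infty$ and then
$\ka\to0$. In particular $r_0=o(\ka^2)$.

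Fix $\de_0>0$ so that, for systems within $\de_0$ of $\Si_0$, the covectors
within $\de_0$ of $d\phi_0(D_{20})$ are admissible, with bounded controls.

\begin{definition}
A ball $B=(y,P,r)$ in $\Si_i$, with $P\in\hat\cP$, is \emph{flat} if
\begin{enumerate}
\item[(a)] $r\le r_0$ and $|y|+|P-P^{(2)}|\le\ep_i$;
\item[(b)] $|P^{(2)}-\phi_0|\le2K\ka$ and $\ell(P^{(2)})=\ell(\phi_0)$;
\item[(c)] $\Si_B$ is within $\de_0$ of $\Si_0$;
\item[(d)] $(F_i-P)_B\ge-\ka$ on $D_{20}$ and $\inf_{D_1}(F_i-P)_B\le\ka$;
\item[(e)] $|D_{20}\setminus\Ph_B^{-1}A_i|\le\ep_i$.
\end{enumerate}
\end{definition}

By Theorem \ref{model} the ball $B_0$ is flat. Flatness improves itself.

\begin{lemma}\label{improve}
For flat balls $\Si_B=\Si_0+o(1)$. Moreover there is $g_B\in\cK$ whose
distance from $(F_i-P)_B/\ka$ is $o(1)$, in a metric for $\Gamma$-convergence
on $D_{20}$.
\end{lemma}

\begin{proof}
Fix $\ka$. Any sequence of flat balls with $i\to\infty$ has a small
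subsequence, with $P\to\phi$ and a limit $(\Si,F,D_{20})$. Take a smooth
$h\ge0$ that vanishes on $D_1$ and equals $3$ outside $D_2$. By (d) there is a
contact $(x,\phi-\ka h)$ with $x\in D_2$. By Lemma \ref{extremal} the ball
$(x,\phi-\ka h,1)$ rescales $\Si$ to $\Si_0$. It rescales $\phi$ to some
$\phi'\in\hat\cP$ with $\phi'^{(2)}=\phi$ and lower terms $O(\ka)$.

On the other hand, the ball $(0,\phi,1)$ rescales $\Si$ to itself. By the
composition rule, $\Si$ is therefore the system of a ball $(x',\phi',1)$ in
$\Si_0$, with $x'$ bounded. So $\Si\to\Si_0$ as $\ka\to0$, by Theorem
\ref{model} and continuity. The second claim now follows from Corollary
\ref{linear}.
\end{proof}

We fix such $g_B$, with $g_{B_0}=0$, and put $\mu_B=-Lg_B$.

Let $B$ be flat and let $B'=(\Ph_B(x),P',\tau r)$, with $(x,\tau)$ in a
compact subset of $\R^d\times(0,\infty)$, $P'\in\hat\cP$ and
$(P'-P)_B=o(1)$. The composition rule and continuity give
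\begin{equation}\label{transition}
\Si_{B'}=\Si_0+o(1),\qquad
\Ph_B^{-1}\Ph_{B'}=\Ph_{x,\tau}+o(1)\quad\text{in }C^\infty_{\rm loc},
\end{equation}
and the two controls differ by $O(r)$. If $B'$ is also flat and $B(19)$ meets
$B'(19)$, then
\begin{equation}\label{consistent}
q=(P'-P)_B/\ka=O(1),\qquad
g_{B'}=\tau^{-2}(g_B-q)\circ\Ph_B^{-1}\Ph_{B'}+o(1)
\end{equation}
in $L^1$ on the overlap of these sets. Indeed, the second relation is exact
for the rescalings of $F_i$. If $q$ were unbounded along a sequence, then by
(S1) it would tend to $\pm\infty$ on an open part of the overlap of $B(20)$
and $B'(20)$. By (d) one of the two limits in $\cK$ would be infinite there,
contrary to Lemma \ref{potential}. The same lemma then gives the convergence
in $L^1$.

Call a flat ball \emph{bad} if one of the following holds:
\begin{equation}\label{bad}
|D_{20}\setminus\Ph_B^{-1}A_i|>\ep_i^2,\qquad
|P^{(2)}-\phi_0|>K\ka,\qquad \mu_B(D_{10})>\mu_0 .
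\end{equation}

\begin{lemma}\label{child}
Let $B$ be flat and not bad, and let $y'\in B(1)$. There is a ball
$B'=(y',P',\rho r)$ satisfying {\rm(b)--(e)}, with $(P'-P)_B=O(\ka)$.
\end{lemma}

\begin{proof}
On $D_{10}$ write $g_B=h+v$, where $v\ge0$ is the convolution of
$\mu_B|_{D_{10}}$ with the fundamental solution. Then
$\|v\|_{L^1(D_{10})}\le C_0\mu_0$ and $Lh=0$. By hypoellipticity the
derivatives of $h$ on $D_2$ are uniformly bounded. Let $x=\Ph_B^{-1}(y')$, and
let $q$ be the Taylor polynomial of $h$ at $x$ of weighted degree two, in the
group $(\R^d,*)$. Then $q\in\cP$, $|q|\le C_0$, and $\ell(q^{(2)})=Lq=0$.

The function $\rho^{-2}(g_B-q)\circ\Ph_{x,\rho}$ is at least $-C_0\rho$ on
$D_{21}$. Its mean over $D_{1/2}$ is at most
$C_0\rho+C_0\mu_0\rho^{-\mathsf Q-2}$, and we choose $\mu_0$ to make this at
most $\frac12$. Put $P'=P+\ka\tilde q$, with $\tilde q$ as in (S2). Then (d)
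follows from Lemma \ref{improve}, and (c) from \eqref{transition}. Conditions
(b) and (e) hold because $B$ is not bad.
\end{proof}

We now construct generations of flat balls, with radii $r_n=\rho^nr_0$.
Generation zero is $B_0$, and $\Omega_1=B_0(1)$. Suppose that each point of
$\Omega_n$ lies in $B(1)$ for some $B$ of generation $n-1$ that is not bad.
Choose such a \emph{parent} $B$ and apply Lemma \ref{child} at the point.
Generation $n$ is a maximal family of the resulting balls for which the sets
$B(1/3)$ are disjoint. Put
$$
\Omega_{n+1}=\Omega_n\setminus\bigcup\{B(30): B\text{ is bad, of generation }n\}.
$$

Let us check that the induction continues. Along a line of descent the
centres $\hat y$ and the controls $u$ change by $O(r_n)$ at each step. So
they tend to zero with $1/i$, uniformly in $n$. The lower terms of $P$ are
determined by $P^{(2)}$ and the linear equations $P(\hat y)=0$ and
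$dP(y)(Y_a(u))=0$, $w_a=1$. They too tend to zero uniformly, which gives (a).

Next, if $B(100)$ and $B'(100)$ meet for two new balls, then the sets $B(2)$
of their parents meet. By induction \eqref{transition} applies to the parents.
Then \eqref{consistent} bounds the difference of their polynomials, with a
constant independent of $n$. So \eqref{transition} applies to $B$ and $B'$.
Thus nearby balls of nearby generations are arranged, up to $o(1)$, like
metric balls in $(\R^d,*)$. In particular:
\begin{itemize}
\item the sets $B(1)$ of generation $n$ cover $\Omega_n$, and the sets $B(100)$
of one generation have overlap bounded by $C_0$;
\item $B(100)\subset B'(1+101\rho)$ if $B'$ is the parent of $B$;
\item if $B'$ is bad, then $B'(29)$ is disjoint from $B(100)$ for every $B$ of
a later generation.
\end{itemize}

\begin{thm}\label{packing}
The parameters can be chosen so that $\sum_{B\ \rm bad}|B(30)|\le\frac12$.
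\end{thm}

The proof occupies the next section.

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{packing} there is a point $y\in\bigcap_n\Omega_n$. Choose
$B_n=(y_n,P_n,r_n)$ of generation $n$ with $y\in B_n(1)$. By (e) the point
$y$ lies in the closed set $A_i$.

The controls satisfy $u_{n+1}-u_n=O(r_n)$ and their covectors are bounded. So
they converge to a normal control $a=u_n+O(r_n)$, and
$r_n\al_{u_n,r_n}^{-1}Z_i^a$ is bounded. Lift $y$ so that $F_i(\hat y)=0$.
Then $P_n(\hat y)\to0$ by (d) and the continuity of $F_i$. Hence
$P_n(\hat y)=O(r_n^2)$ by \eqref{consistent}.

Thus $\hat y$ has bounded coordinates in the rescaling by $B_n$. So does
$\hat y\cdot k$, for $k$ as in \eqref{good} with $\la\le cr_n$, and it
projects into $B_n(2)$ if $c$ is a small constant. Now (d) gives
$$
F_i(\hat y\cdot k)\ge P_n(\hat y\cdot k)-\ka r_n^2\ge-Cr_n^2 .
$$
Choosing $r_n$ comparable to $\la$, we see that $y$ is good. It corresponds to
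a point of $A$, and Lemma \ref{junction} applies.
\end{proof}

\section{The square function estimate}

To prove Theorem \ref{packing} we keep only the generations up to some $N$,
and obtain bounds independent of $N$. Constants implied by $\lesssim$ may
depend on $\rho$ and $\theta$, but not on $K$, $\ka$, $i$ or $N$. We write
$P^B$ for the polynomial of the ball $B$.

We first replace $F_i$ by a smooth potential. Fix a smooth $0\le b\le1$ that
equals one on $D_{3/2}$ and is supported in $D_2$. Order the balls of
generation $n$ and put
$$
\chi^B=(b\circ\Ph_B^{-1})\prod_{B'<B}(1-b\circ\Ph_{B'}^{-1}),\qquad
\zeta_n=\sum\nolimits_n\chi^B,\qquad \zeta_{N+1}=0,
$$
where $\sum_n$ is the sum over generation $n$. Then $0\le\zeta_n\le1$, and
$\zeta_{n-1}=1$ on $B(100)$ for $B$ of generation $n\ge1$.

Call $B$ of generation $n$ \emph{terminal} if $\zeta_{n+1}<1$ somewhere on
$B(3)$. Near such a point there is a set of measure comparable to $|B|$ on
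which $\zeta_{n+2}=0$ and, if $n\ge1$, $\zeta_{n-1}=1$. These sets have
bounded overlap, so
\begin{equation}\label{terminal}
\sum_{B\ \rm terminal}|B|\le C(\rho).
\end{equation}

By Lemma \ref{potential} we can choose smooth $\tilde g_B$, with
$\tilde g_{B_0}=0$, such that $\|\tilde g_B-g_B\|_{L^1(D_{10})}\le\theta$ and
$\|\tilde g_B\|_{C^4}\lesssim1$. Define $S^0=P_0$,
$$
S^n=(1-\zeta_n)S^{n-1}+\sum\nolimits_n\chi^B
\bigl(P^B+\ka r_n^2\,\tilde g_B\circ\Ph_B^{-1}\bigr),\qquad S=S^N=S^{N+1}.
$$
For $B$ of generation $n$, only the generations $n-1$, $n$, $n+1$ enter
$S^{n+1}$ on $B(10)$. Hence \eqref{consistent} gives, on $D_{10}$,
\begin{equation}\label{glued}
\begin{aligned}
\|(S^{n+1}-P^B)_B\|_{C^4}&\lesssim\ka,\\
\|(S^{n+1}-P^B)_B/\ka-g_B\|_{L^1}&\le C(\rho)\theta+o(1).
\end{aligned}
\end{equation}
Moreover $S=S^{n+1}$ where $\zeta_{n+1}<1$, and
$|S^{j+1}-S^j|\lesssim\ka r_j^2$.

Next we decompose $S$ by scales. Put $Q^{B_0}=P_0$, and for the other balls
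let $Q^B\in\hat\cP$ be the best approximation to $S$ in $L^2(B(10))$. Set
$$
\varepsilon_B=\|(S-Q^B)_B\|_{L^2(D_{10})} .
$$
Then $\varepsilon_B\lesssim\ka$ and $|(Q^B-P^B)_B|\lesssim\ka$. For $B$ of
generation $n$, let $\be_B$ be the sum of the $\varepsilon_{B'}$ over the
balls of generations $n-1$, $n$, $n+1$ with $B'(2)\cap B(3)\neq\emptyset$,
increased by $\ka$ if $B$ is terminal. For these balls
$|(Q^{B'}-Q^B)_B|\lesssim\be_B\lesssim\ka$. By \eqref{terminal},
\begin{equation}\label{energy}
\cE^2:=\sum_B\be_B^2|B|\lesssim\ka^2+\sum_B\varepsilon_B^2|B| .
\end{equation}
Let $\be_n(y)$ be the largest $\be_B$ in generation $n$ with $y\in B(3)$, or
zero if there is none. Put $S_0=P_0$ and
$S_n=\sum_n\chi^BQ^B+(1-\zeta_n)S$ for $n\ge1$. Then $S_{N+1}=S$ and
\begin{equation}\label{pieces}
S_{n+1}-S_n=\sum\nolimits_nh^B,\qquad h^B=\chi^B(S_{n+1}-Q^B),\qquad
\|(h^B)_B\|_{C^3}\lesssim\be_B .
\end{equation}

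We measure second derivatives in frames that follow these approximations. For
$w_a=1$ and $y\in B(10)$ put $Y^B_a(y)=Y_a(u_{dQ^B(y)})$, modulo $e_0$. Define
$$
Y^0=Y^{B_0},\qquad Y^n=(1-\zeta_n)Y^{n-1}+\sum\nolimits_n\chi^BY^B,\qquad
M_n=\bigl(Y^n_aY^n_b(S_n-P_0)\bigr)_{ab},
$$
with frozen vectors. The matrix functions $M_n$ are supported in $B_0(2)$, and
$M_0=0$. We write $M=M_{N+1}$ and $\Lambda M=\sum\Lambda^{ab}M_{ab}$.

Let $B$ be a ball of the last generation, up to $n$, with $\chi^B(y)>0$.
Since all our frames tend to $(e_a)$ as $i\to\infty$, we get
\begin{equation}\label{pointwise}
\bigl|M_n(y)-\bigl(e_ae_b((P^B)^{(2)}-\phi_0)\bigr)_{ab}\bigr|\lesssim\ka,
\qquad |\Lambda M_n|\lesssim\ka .
\end{equation}
Here the constant matrix is computed in $\Si_0$. The second bound is
independent of $K$ because of the equality in (b).

The following lemma says that the turning of the frame contributes only
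quadratic errors.

\begin{lemma}\label{atoms}
We have $M_{n+1}-M_n=\sum_na^B+R_n$. Here $a^B$ is supported in $B(2)$, has
mean zero, and $\|a^B\circ\Ph_B\|_{C^1}\lesssim\be_B$. The remainder $R_n$ is
supported in the union of these sets. In the charts of generation $n$, it and
its first derivatives are $\lesssim\be_n^2+r_n$.
\end{lemma}

\begin{proof}
Start with $a^B=Y^BY^Bh^B$. On $B(2)$ we have
$$
M_{n+1}-M_n=Y^nY^n\sum\nolimits_nh^{B'}
+(Y^{n+1}Y^{n+1}-Y^nY^n)\bigl((S_{n+1}-Q^B)+(Q^B-P_0)\bigr).
$$
In the system $\Si_B$ the normal control depends smoothly on the covector,
with uniform bounds. So in the chart of $B$ the rescaled frames $r_nY^n$ and
$r_nY^{n+1}$ differ from $r_nY^B$ by $\lesssim\be_B$ in $C^1$. Thus the terms
with $h^{B'}$ and $S_{n+1}-Q^B$ give $\sum_na^{B'}$, up to an error
$\lesssim\be_n^2$. The polynomial $Q^B-P_0$ has bounded coefficients. The
frames before rescaling differ by $O(r_n)$, with their derivatives in the
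chart, because the controls do. So the last term is $O(r_n)$.

It remains to estimate the mean of $a^B$. Work in $\Si_B$, and write
$\sum_cY_a^c(x)e_c$ for the rescaled frame. Left-invariant fields have zero
divergence, so the integral of $a^B\circ\Ph_B$ is
$$
\int(h^B)_B\sum_{c,c'}e_{c'}e_c\bigl(Y_a^cY_b^{c'}\bigr)\,dx .
$$
By (S1) and (S3) the following statements hold up to $O(r_n)$ in $C^2$. The
differential of $(Q^B)_B$, and hence the frame, depends only on $x^{(1)}$.
For $w_c=1$ the coefficient $Y_a^c$ is constant. The function $e_cx^{(1)}$ is
constant, and it is zero for $w_c>1$. So every term of the sum is $O(r_n)$.
We remove the mean by a multiple of $b\circ\Ph_B^{-1}$, which we add to $R_n$.
\end{proof}

A ball of generation $j\ge n$ has Euclidean diameter $\lesssim4^{n-j}$ in the
chart of a ball of generation $n$ that it meets. This follows by iterating
\eqref{transition}, since $\Ph_{x,\rho}$ has Lipschitz constant at most
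$C_0\rho$ on the relevant sets. Suppose that $\psi^B$ is supported in $B(10)$,
has mean zero, and $\|\psi^B\circ\Ph_B\|_{C^1}\lesssim1$. Then
$|\int\psi^B\psi^{B'}|\lesssim4^{n-j}|B'|$ for $B$, $B'$ of generations
$n\le j$. Schur's test and duality give
\begin{equation}\label{bessel}
\Bigl\|\sum c_B\psi^B\Bigr\|_2^2\lesssim\sum c_B^2|B|,\qquad
\sum|B|^{-1}\Bigl(\int f\psi^B\Bigr)^2\lesssim\|f\|_2^2 .
\end{equation}
In particular $H=\sum_Ba^B$ satisfies
\begin{equation}\label{H}
\int H=0,\qquad\|H\|_2\lesssim\cE,\qquad\|M-H\|_1\lesssim\cE^2+r_0 .
\end{equation}

\begin{lemma}\label{upper}
$\|\Lambda H\|_2^2\lesssim\ka^2+\ka\,\cE^2$.
\end{lemma}

\begin{proof}
Put $I_n=\sum_{j<n}\Lambda R_j$. Telescoping the squares gives
\begin{align*}
\|\Lambda M\|_2^2-\|\Lambda H\|_2^2
&=\sum_{n=0}^N\int(\Lambda M_{n+1}+\Lambda M_n)\,\Lambda R_n\\
&\quad+\sum_{n=0}^N\int(I_{n+1}+I_n)\sum\nolimits_n\Lambda a^B .
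\end{align*}
The first sum is $\lesssim\ka(\cE^2+r_0)$ in absolute value, by
\eqref{pointwise}. For $B$ of generation $n\ge j$, the vanishing mean of $a^B$
gives
$$
\Bigl|\int\Lambda R_j\,\Lambda a^B\Bigr|
\lesssim\ka\,4^{j-n}\int_{B(3)}(\be_j^2+r_j).
$$
So the second sum has the same bound. Finally $\|\Lambda M\|_2\lesssim\ka$.
\end{proof}

\begin{lemma}\label{lower}
$\cE^2\lesssim\ka^2+\|\Lambda H\|_2^2$.
\end{lemma}

\begin{proof}
For $B$ of generation $n\ge1$ put $f=(S-Q^B)_B$ and
$$
W_B^2=\sum_j2^{-|j-n|}\,|B|^{-1}\int_{B(10)}\be_j^2,
\qquad\text{so that}\qquad \sum_BW_B^2|B|\lesssim\cE^2 .
$$
By \eqref{pieces}, and comparison of the polynomials $Q$ along lines of
descent, we have on $D_{10}$, for each fixed $J\ge1$,
\begin{equation}\label{split}
\|(S-S_{n+J})_B\|_{L^2}\lesssim2^{-J}W_B,\qquad
\|(S_{n+J}-Q^B)_B\|_{C^2}\le C_JW_B .
\end{equation}
Here $S_j=S$ for $j>N$. Thus $f/W_B$ lies in a fixed compact subset
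$\mathcal C$ of $L^2(D_{10})$, unless $W_B=0$, in which case $f=0$.

If $Lv$ is constant on $D_5$ and $x\in\overline D_1$, then hypoellipticity and
Taylor's formula show that $\rho^{-2}v\circ\Ph_{x,\rho}$ is within
$C_0\rho\|v\|_{L^2(D_{10})}$ of $\cP$ in $L^2(D_{11})$. By compactness, for
each $\sigma>0$ there is therefore a finite set $\Psi\subset C_c^\infty(D_5)$
of functions of mean zero such that, for all $v\in\mathcal C$, this distance
is at most
$C_0\rho\|v\|_2+\sigma+\sum_{\psi\in\Psi}|\langle Lv,\psi\rangle|$. By
\eqref{transition}, (S1) and (S2), every child $B'$ of $B$ thus satisfies
\begin{equation}\label{decay}
\varepsilon_{B'}\le C_0\rho\,\varepsilon_B+3\sigma W_B
+2\sum_{\psi\in\Psi}|\langle Lf,\psi\rangle| .
\end{equation}

We compare $Lf$ with $\Lambda H$. By \eqref{split}, replacing $f$ by
$(S_{n+J}-Q^B)_B$ changes $\langle Lf,\psi\rangle$ by at most
$C_\sigma2^{-J}W_B$. In the chart of $B$ the rescaled frame $Y^{n+J}$ is that
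of \eqref{L}, up to $o(1)$. Also $Y^{n+J}Y^{n+J}(Q^B-P_0)$ is constant up to
$O(r_n)$. Therefore
$$
L(S_{n+J}-Q^B)_B=\Lambda M_{n+J}\circ\Ph_B+\text{const}+o(1)W_B+O(r_n).
$$
Now $M_{n+J}$ is $H$, minus the $a^{B''}$ of generations at least $n+J$, plus
the $R_j$ with $j<n+J$. Since the $a^{B''}$ have mean zero, their total
pairing with $\psi$ is at most $C_\sigma2^{-J}W_B$. Since $\psi$ has mean
zero, the pairing with $R_j$ gains the factor $4^{j-n}$ when $j<n$. So the
remainders contribute at most $C_{\sigma,J}(\ka W_B+4^{-n}r_0)$. Altogether,
$$
|\langle Lf,\psi\rangle|\le|\langle\Lambda H\circ\Ph_B,\psi\rangle|
+\bigl(C_\sigma2^{-J}+o(1)\bigr)W_B+C_{\sigma,J}4^{-n}r_0 .
$$

Choose $J$ large in terms of $\sigma$. Square \eqref{decay}, multiply by
$|B'|$ and sum. The children of $B$ have total measure at most $C_0|B|$, so
the first term is absorbed by our choice of $\rho$. Using \eqref{bessel}, and
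$\varepsilon_B\lesssim\ka$ in the generations zero and one, we obtain
$$
\sum\varepsilon_B^2|B|\lesssim\ka^2+\sigma^2\cE^2+C_\sigma\|\Lambda H\|_2^2 .
$$
For small $\sigma$, the claim follows from \eqref{energy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{packing}]
Lemmas \ref{upper} and \ref{lower} give $\cE\lesssim\ka$. Hence, by \eqref{H},
\begin{equation}\label{final}
\|M\|_1\lesssim\ka,\qquad \int\Lambda M=o(\ka).
\end{equation}
The sets $B(20)$ of all bad balls have bounded overlap. We treat the three
cases of \eqref{bad} in turn.

In the first case $\ep_i^2|B|\lesssim|B(20)\setminus A_i|$. So these balls
have total measure $\lesssim\ep_i$.

In the second case \eqref{pointwise} gives $|M|\gtrsim K\ka$ on $B(1)$, once
$K$ is large. Indeed, no later generation meets $B(1)$, and a homogeneous
element of $\cP$ is determined by its derivatives $e_ae_b$. By \eqref{final}
these balls have total measure $\lesssim1/K$.

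For the third case put $\xi^B=\chi^B(1-\zeta_{n+1})$, where $n$ is the
generation of $B$. These functions vanish unless $B$ is terminal, and their
sum is one on the support of $M$. Where $\xi^B\ne0$, condition (b) and
\eqref{L} give
$$
\Lambda M\circ\Ph_B=L(S^{n+1}-P^B)_B+o(\ka).
$$
Multiply by $\xi^B$, integrate by parts, and sum over $B$. By
\eqref{terminal}, \eqref{glued} and \eqref{final},
\begin{equation}\label{mass}
\sum_B|B|\int\xi^B\circ\Ph_B\,d\mu_B\le C(\rho)\theta+o(1).
\end{equation}
All terms on the left are non-negative.

Let $B'$ be a bad ball of generation $n$ with $\mu_{B'}(D_{10})>\mu_0$. On
$B'(15)$ the $\xi^B$ sum to one, and only boundedly many of them are non-zero,
all of the generations $n-1$ and $n$. Multiply them by a cutoff between
$B'(10)$ and $B'(15)$, and apply \eqref{consistent}. There $Lq=o(1)$, by (b).
It follows that these balls contribute at least $c(\rho)(\mu_0-o(1))|B'|$ to
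\eqref{mass}. Each $B$ is used for boundedly many $B'$. So the balls of the
third kind have total measure at most $C(\rho)\theta/\mu_0+o(1)$.

Choosing $\theta$, $K$, $\ka$ and $i$ in this order makes all three sums as
small as we wish, uniformly in $N$. This completes the proof.
\end{proof}

\end{document}
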